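\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[On universality to all orders]
{On universality to all orders for $\beta$-ensembles in random matrix theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove complete asymptotic expansions for the local statistics of
$\beta$-ensembles, for every $\beta>0$ and every analytic one-cut regular
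potential. At the edge, each correction to the Tracy--Widom law is a
combination of derivatives of that law with polynomial coefficients, and
the optimal rate of convergence is $N^{-2/3}$. In the bulk, the expansion
also contains oscillating terms, with the exponents $2n^2/\beta$ of
Haldane's theory and with universal profiles.
\end{abstract}
\maketitle

For $\beta>0$ put $\kappa=\beta/2$, and let
$\lambda_1\geq\dots\geq\lambda_N$ have density proportional to
\begin{equation}\label{ens}
 \prod_{i<j}|\lambda_i-\lambda_j|^\beta\,e^{-\kappa N\sum_iV(\lambda_i)}.
\end{equation}
Throughout, $V$ is real analytic on $\R$, $\inf V''>-\infty$, and
$V(x)/\log|x|\to\infty$ as $|x|\to\infty$. We assume that $V$ is
\emph{one-cut regular}: after an affine change of variable, its equilibrium
measure $\mu$ has density
$$
 \rho(x)=\frac1{2\pi}S(x)\sqrt{4-x^2}\quad\text{on }[-2,2],\qquad
 S>0\text{ on }[-2,2],
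$$
and $V_{\rm eff}(x)=V(x)-2\int\log|x-y|\,d\mu(y)$ attains its minimum only
on $[-2,2]$. The function $S$ is real analytic. Set
$$
 u(x)=\mu([x,\infty)),\qquad \gamma=S(2)^{2/3},\qquad
 \alpha=\frac1{20}+\frac{2S'(2)}{5S(2)}.
$$
Let $\cU$ be the algebra of noncommutative polynomials in
$\ell_0,\ell_1,\dots$. It acts on functions of any number $k$ of variables by
$$
 \ell_n=\sum_{l=1}^kx_l^n\frac{\pa}{\pa x_l}.
$$

Universality for \eqref{ens} is known \cite{BEY1,BEY2,KRV,Sh,BFG}. At the
edge, the variables $\gamma N^{2/3}(\lambda_i-2)$ converge to the points
$\fa_1>\fa_2>\cdots$ of the Airy$_\beta$ process \cite{RRV}. We write $F_k$
for the distribution function of $\fa_k$, so that $F_1$ is the
Tracy--Widom law with parameter $\beta$. In the bulk, the unfolded points
$X_i=Nu(\lambda_i)$ converge locally to the Sine$_\beta$ process \cite{VV},
normalized to have intensity one.

We show that both limits are the first terms of complete expansions, and that
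the potential enters these expansions only through elements of $\cU$.

\begin{theorem}\label{thm1}
There are a constant $b$ and elements $L_2,L_3,\ldots\in\cU$ without
constant term, depending only on $V$ and $\beta$, such that the following
holds for $\xi_i=\gamma N^{2/3}(\lambda_i-2-b/N)$ and every integer $m\geq2$.

(i) For fixed $i_1<\dots<i_k$ and every Schwartz function $\psi$ on $\R^k$,
\begin{equation}\label{edge}
 \E\,\psi(\xi_{i_1},\dots,\xi_{i_k})
 =\E\Big(\psi+\sum_{j=2}^{m-1}N^{-j/3}L_j\psi\Big)(\fa_{i_1},\dots,\fa_{i_k})
 +O(N^{-m/3}).
\end{equation}
The implied constant is bounded by a Schwartz seminorm of $\psi$.

(ii) There are polynomials $p_{jl}$, finitely many for each $j$ and
independent of $k$, such that for each fixed $k$, uniformly in $s\in\R$,
\begin{equation}\label{cdf}
 \PP(\xi_k\leq s)=F_k(s)+\sum_{j=2}^{m-1}N^{-j/3}\sum_{l\geq1}
 p_{jl}(s)F_k^{(l)}(s)+O(N^{-m/3}).
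\end{equation}
The expansion begins
\begin{equation}\label{first}
 \PP(\xi_k\leq s)=F_k(s)+\frac1{\gamma N^{2/3}}
 \Big(\alpha s^2F_k'(s)-\frac{1+4\alpha}{8\beta}F_k''(s)\Big)+O(N^{-1}).
\end{equation}

(iii) Let $V=x^2/2$ and $N'=N+\frac12-\frac1\beta$. Then the variables
$N'^{1/6}(\sqrt N\lambda_i-2\sqrt{N'})$ have expansions of the forms
\eqref{edge} and \eqref{cdf} in integer powers of $N'^{-2/3}$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $k\geq0$. There are distributions $\cP_n$ on $\R^k$, $n\in\Z$, which do
not depend on $V$, and elements $L_{n,j}(u)\in\cU$, $j\geq0$, with
coefficients smooth in $u\in(0,1)$, with the following property. Let
$\chi\in C_c^\infty(0,1)$, $\psi\in C_c^\infty(\R^k)$, and let $f$ have
Fourier transform in $C_c^\infty(\R)$. Then for every $m>0$, uniformly in
$X\in\R$,
\begin{equation}\label{bulk}
\begin{aligned}
 &\E\sum_{i\leq N-k}\chi(X_i/N)\,f(X_i-X)\,\psi(X_{i+1}-X_i,\dots,X_{i+k}-X_i)\\
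 &\quad=\sum_{2n^2/\beta+j<m}N^{-2n^2/\beta-j}
 \int\chi(x/N)f(x-X)\,e^{-2\pi\ii nx}\,\cP_n\big(L_{n,j}(x/N)\psi\big)\,dx\\
 &\qquad+O(N^{-m}).
\end{aligned}
\end{equation}
Each $L_{n,0}(u)$ is a nonzero scalar, $L_{0,0}=1$, and $\cP_0$ is the law
of the first $k$ positive points under the Palm measure of Sine$_\beta$.
\end{theorem}

Taking $X=Nu(x_0)$ in \eqref{bulk} gives the statistics at a fixed energy
$x_0\in(-2,2)$. In particular, for these test functions bulk universality
holds with error $O(N^{-\min(1,2/\beta)})$.

For $\beta=1,4$ and weights $e^{-V}$ with $V$ a polynomial, universality was
established by Deift and Gioev \cite{DG,DG2}. The determinant estimate on
which their argument rests was given a short proof by Costin, Deift and Gioev
\cite{CDG}, who pointed out that higher order asymptotics of log gas
partition functions were then available only for $\beta=2$. For partition
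functions and other macroscopic quantities, Borot and Guionnet \cite{BG}
have since obtained expansions to all orders for every $\beta$. For local
statistics at general $\beta$, the universality theorems cited above, and the
recent characterization by loop equations \cite{BH}, identify the leading term.

Beyond the leading term, the closest results concern the classical weights.
Choup \cite{C} computed the first edge correction for GUE, and Johnstone and Ma
\cite{JM} proved the rate $N^{-2/3}$ for GUE and GOE. Forrester and Trinh
\cite{FT} found the optimal centering, and the rate $N^{-2/3}$ for the
density, when $\beta$ is even. Bornemann \cite{Bo} proved expansions for the
Gaussian and Laguerre ensembles with $\beta=2$, and found that the terms he
computed are combinations of derivatives of the limit law with polynomial
coefficients. For $\beta=1,4$ he derived the terms under hypotheses which
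include this linear form. Theorem \ref{thm1} proves the existence of the
expansion and its linear form at every order, for every $\beta$ and every $V$
as above. In the bulk, the exponents $2n^2/\beta$ are those of Haldane's theory
of one-dimensional fluids \cite{H}. Desrosiers and Forrester \cite{DF}
obtained the leading oscillating terms for the Gaussian and Laguerre densities
with even $\beta$. For the related problem of long range correlations in
Sine$_\beta$ itself, see \cite{DM,A}.

Our proof uses two deformations. The first joins $V$ to the Gaussian
potential and is controlled by loop equations. Here we follow
\cite{J,BG,BFG}, but carry a local observable through the equations. The second
passes from $N$ to $N-1$ by sending one entry of the tridiagonal model of
\cite{DE} to infinity. The main point is that this deformation obeys an exact
closed equation, \eqref{exact} below. It may be viewed as a finite $N$,
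many-eigenvalue relative of the equation of Bloemendal and Vir\'ag \cite{BV} for
rank one perturbations. In both deformations the observable is acted on only
by vector fields $\sum_ih(\lambda_i)\pa_i$, and this is the origin of $\cU$.
We obtain a recurrence in $N$ which is valid to all orders, and solve it
starting from $N=\infty$.

\begin{remark}
The proof gives $b=(\frac12-\frac1\beta)b_V$ with $b_V$ independent of
$\beta$, and $b_V=1$ for $V=x^2/2$. For the potentials $V=cx^{2r}$ that underlie
\cite{CDG}, one has $\gamma=r^{2/3}$ and $\alpha=(16r-13)/60$. We do not
evaluate $\cP_n$ for $n\neq0$, and we do not claim that all of these
distributions are nonzero.
\end{remark}
\centerline{-----------------------}

We begin with a lemma on formal series. Let $\eps=N^{-1/d}$, where $d=1$ or
$3$. For quantities depending linearly on a test function, we write
$Z\simeq\sum_j\eps^jZ_j$ if for each $m$, and all large $N$, the difference
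$Z-\sum_{j<m}\eps^jZ_j$ is at most $C_m\eps^m$ times a seminorm of the test
function. The seminorm may depend on $m$, and the $Z_j$ may depend on $N$.
The product $\Lambda T$ of a functional and an operator means
$\psi\mapsto\Lambda(T\psi)$. In the lemma, all functionals are uniformly
bounded by the sup norm, and all operators are differential operators that are
continuous on the test space and independent of $N$.

\begin{lemma}\label{lem3}
(i) Suppose $\pa_\tau\Lambda_\tau\simeq\Lambda_\tau A(\tau)$ for $\tau$
between $\tau_0$ and $\tau_1$, where $A=\sum_{j\geq0}\eps^jA_j$ and $A_0$
is a multiplication operator (zero, if the test space is the Schwartz space).
Suppose that the coefficients and the error bounds are integrable in $\tau$.
Then $\Lambda_{\tau_1}\simeq\Lambda_{\tau_0}T(\tau_0)$, where $T$ is the
formal series solving $\pa_\tau T=-AT$, $T(\tau_1)=1$.

(ii) Suppose $\Lambda_{N-1}\simeq\Lambda_NT(N)$, where
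$T(N)=1+N^{-1}(p+\sum_{j\geq1}\eps^jR_j)$ and $p\geq0$ is a constant. Then
$N^p\Lambda_N$ converges to a continuous functional $\Lambda_\infty$, and
$\Lambda_N\simeq\Lambda_\infty L(N)$. Here
$L(N)=N^{-p}(1+\sum_{j\geq1}\eps^jL_j)$ is the unique formal series of this
form with $L(N-1)=L(N)T(N)$.
\end{lemma}
\begin{proof}
(i) Since $A_0$ is a multiplication operator, the coefficients of $T$ are
differential operators, found by successive quadratures. If $T^{(m)}$ is the
truncated series, then $\pa_\tau(\Lambda_\tau T^{(m)})=O(\eps^m)$, with a
bound integrable in $\tau$.

(ii) The coefficient of $N^{-p-1}\eps^j$ in $L(N-1)=L(N)T(N)$ expresses
$(j/d)L_j$ through the $R$'s and $L_1,\dots,L_{j-1}$. So $L$ exists and is
unique. Let $K(N)$ be the series $L(N)^{-1}$ truncated after $m$ terms, with
$m/d>p+1$. Then
$\Lambda_{N-1}K(N-1)-\Lambda_NK(N)=O(N^{p-m/d})$, and hence
$\Lambda_NK(N)=\Lambda_\infty+O(N^{p+1-m/d})$ for some continuous
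$\Lambda_\infty$. Multiply on the right by the truncation of $N^pL(N)$. This
gives the expansion of $N^p\Lambda_N$ with error $O(N^{p+1-m/d})$, and shows
that $\Lambda_\infty=\lim N^p\Lambda_N$ does not depend on $m$.
\end{proof}

An \emph{observable} is a smooth function $\Phi$ on
$\{\lambda_1\geq\dots\geq\lambda_N\}$ for which all the norms
$$
 \|\Phi\|_r=\max_{0\leq s\leq r}\ \sup_\lambda\ N^{-s}
 \sum_{i_1,\dots,i_s}|\pa_{i_1}\cdots\pa_{i_s}\Phi|
$$
are finite. For observables, $\simeq$ refers to these norms. We say that
$\Phi$ is \emph{localized} in a compact interval $I$ if $\pa_i\Phi=0$ whenever
$\lambda_i\notin I$. For $r\geq1$ and a smooth kernel $K$ on $I^r$, put
$$
 D_K=N^{-r}\sum_{i_1,\dots,i_r}K(\lambda_{i_1},\dots,\lambda_{i_r})\,
 \pa_{i_1}\cdots\pa_{i_r}.
$$
This operator preserves localization, and
$\|D_K\Phi\|_s\leq C\|K\|_{C^s}\|\Phi\|_{r+s}$. Let $\cD$ be the span of the
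nonempty products of such operators with kernels independent of $N$. Divided
differences are denoted by $h[x_1,\dots,x_r]$.

The next two lemmas describe the two deformations. Let $J$ be the symmetric
tridiagonal matrix with independent entries, whose diagonal entries are
centered normal of variance $2/(\beta N)$ and whose off-diagonal entries are
distributed as $\chi_{\beta(N-1)}/\sqrt{\beta N},\dots,
\chi_\beta/\sqrt{\beta N}$. By \cite{DE}, its eigenvalues have the law
\eqref{ens} with $V=x^2/2$. Moreover, the squared first components $w_i$ of its
unit eigenvectors are independent of the eigenvalues and have the Dirichlet
law with all parameters $\kappa$. Let $\E_a$ denote expectation for the
matrix $J+ae_1e_1^T$, and put
$$
 M=\kappa N,\qquad q=q(a,x)=1-ax+a^2,\qquad \theta=a\pa_a.
$$

\begin{lemma}\label{lem4}
Let $\Phi$ be localized in $I$. Then
\begin{equation}\label{exact}
\begin{gathered}
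 \pa_a\E_a\Phi=\int_0^\infty\E_{ae^{-v}}\big[D_{g(a,v,\cdot)}\Phi\big]\,dv,\\
 g(a,v,x)=M\exp\Big(-M\int_0^vq(ae^{-v'},x)\,dv'\Big).
\end{gathered}
\end{equation}
Suppose that $I\subset(-2,2)$, or that $I\subset(-2,\infty)$ and $a\leq0$.
Then
\begin{equation}\label{aflow}
 \pa_a\E_a\Phi\simeq\sum_{j\geq0}N^{-j}\E_a[A_j(a)\Phi],\qquad A_j(a)\in\cD,
\end{equation}
where the coefficients and the error bounds are $O((1+a^2)^{-1})$, and
$$
 A_0=D_{1/q},\qquad
 A_1=\frac a\kappa\big(D_{\pa_aq/q^3}-D_{1/q}D_{1/q^2}\big).
$$
\end{lemma}

For $0\leq t\leq1$ let $V_t=(1-t)x^2/2+tV$. This potential is one-cut
regular, with $S_t=1-t+tS$, and we attach the index $t$ to all associated
objects. Fix a compact interval $I_0$ which contains $[-2,2]$ in its interior
and on which $S>0$. Let $\E^t$ denote expectation for the ensemble with
potential $V_t$, conditioned to lie in $I_0$. The function
$$
 h_t=(u_1-u_0)/\rho_t
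$$
extends analytically to $I_0$ and vanishes at $\pm2$, since near each
endpoint $u_1-u_0$ is $(4-x^2)^{3/2}$ times an analytic function. Clearly
\begin{equation}\label{transport}
 \pa_tu_t+h_tu_t'=0.
\end{equation}

\begin{lemma}\label{lem5}
Uniformly in $t\in[0,1]$,
\begin{equation}\label{tflow}
 \pa_t\E^t\Phi-N\E^t[D_{h_t}\Phi]\simeq\sum_{j\geq0}N^{-j}\E^t[B_j(t)\Phi],
 \qquad B_j(t)\in\cD.
\end{equation}
Here $B_0=\frac1\kappa D_{K_t}+(\frac1\kappa-1)D_{m_t}$, where $m_t$ is a
real function of one variable which does not depend on $\beta$, and
$$
 K_t(x,y)=\frac{h_t[x,y,2,-2]}{S_t(x)S_t(y)}.
$$
\end{lemma}

We postpone the proofs of Lemmas \ref{lem4} and \ref{lem5} to the end of the
paper. We will also use the rigidity theorem of Bourgade, Erd\H os and Yau
\cite[Theorem 2.4]{BEY2}. Under our assumptions, for every $\beta>0$ and
$\delta>0$, with probability $1-O(N^{-\infty})$,
\begin{equation}\label{rig}
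 |\lambda_j-u^{-1}(j/N)|\leq N^{-2/3+\delta}\min(j,N+1-j)^{-1/3},
 \qquad 1\leq j\leq N,
\end{equation}
where $u^{-1}$ takes values in $[-2,2]$. In particular, the conditioning in
$\E^0$ and $\E^1$ is negligible. The following consequence of \eqref{rig}
will take us from smooth test functions to distribution functions.

\begin{lemma}\label{lem6}
Let $z_i=N^{2/3}(\lambda_i-2)$. For fixed $k$ and $\delta>0$,
$$
 \PP(|z_k|\geq N^\delta)+\sup_{|s|\geq N^\delta}|\E e^{\ii sz_k}|=O(N^{-\infty}).
$$
\end{lemma}
\begin{proof}
The first term is covered by \eqref{rig}. We may take $\delta$ small. Put
$R=N^{\delta/4}$, and call $z_j$ \emph{outer} if $z_j\leq-3R$ and \emph{inner}
otherwise. Let $\Omega$ be the event that
$|\#\{j:\lambda_j>x\}-Nu(x)|\leq R$ for all $x\leq2-3RN^{-2/3}$. It depends
only on the outer points. By \eqref{rig}, $\PP(\Omega^c)=O(N^{-\infty})$,
and on $\Omega$ there are $O(R^{3/2})$ inner points.

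Let $h(z)=h_0(z/R)$, where $h_0\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$,
and let $\mathsf d=\sum_ih(z_i)\pa_{z_i}$. The flow of $\mathsf d$ preserves
$\Omega$ and the order of the points. Hence
$\E[1_\Omega\,\mathsf dG]=-\E[1_\Omega\,G\mathcal J]$, where
\begin{gather*}
 \mathcal J=\sum_{i\ \rm inner}(h'+hU)(z_i)
   +\beta\sum_{i<j\ \rm inner}h[z_i,z_j],\\
 U(z)=\beta\sum_{j\ \rm outer}\frac1{z-z_j}-\kappa N^{1/3}V'(2+N^{-2/3}z).
\end{gather*}
On $\Omega$, for $|z|\leq2R$, summation by parts replaces the sum in $U$ by
the corresponding integral against $N\mu$, with error $O(1)$. Since
$V'(2)=2\int(2-y)^{-1}d\mu(y)$ and $\rho$ vanishes like a square root, we get
$U=O(R^{1/2})$. In the same way each derivative of $U$ is $O(1)$. Thus
$\mathsf d^n\mathcal J=O(R^3)$ on $\Omega$ for every $n\geq0$, and $m$
integrations by parts give
$|\E[1_\Omega\,\mathsf d^mG]|\leq C_mR^{3m}\sup|G|$.

Take $G=e^{\ii sz_k}$. Then $\mathsf d^mG=(\ii s)^mG$ when $|z_k|\leq R$, and
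$|\mathsf d^mG|\leq C_m|s|^m$ always. So
$|\E G|\leq C_m(R^3/|s|)^m+O(N^{-\infty})$, uniformly in $|s|\geq1$.
\end{proof}

We turn to the proofs of the theorems, taking Lemmas \ref{lem4} and \ref{lem5}
for granted. We use two families of observables.

\emph{At the edge}, $\eps=N^{-1/3}$ and the test space is the Schwartz space
on $\R^k$. The function $\zeta=-(3\pi u/2)^{2/3}$ continues analytically across
$x=2$, and $\zeta(2+y)=\gamma(y+\alpha y^2+\cdots)$. Put
$\eta_i=N^{2/3}\zeta(\lambda_i)$ and
$$
 \Phi=\psi(\eta_{i_1},\dots,\eta_{i_k})\prod_l\chi_0(\zeta(\lambda_{i_l})),
$$
where $\chi_0$ is a fixed cutoff to a small neighborhood of $0$, equal to $1$
near $0$. Terms in which $\chi_0$ is differentiated are $\simeq0$, because
$\psi$ decays rapidly. By Taylor's theorem, $D_h$ acts on $\psi$ as a series
\begin{equation}\label{Dedge}
 \eps\gamma h(2)\ell_0+O(\eps^3)
\end{equation}
whose coefficients are linear combinations of the $\ell_n$.

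\emph{In the bulk}, $\eps=N^{-1}$ and the test functions $\Psi(u,y)$ are
smooth and supported in a fixed compact subset of $(0,1)\times\R^k$. For
$\omega$ in a compact subset of $\R$, put
$$
 \Phi=\frac1N\sum_{i\leq N-k}e^{\ii\omega X_i}\,
 \Psi(X_i/N,\,X_{i+1}-X_i,\dots,X_{i+k}-X_i).
$$
Let $\tilde h$ be $-h\rho$, regarded as a function of $u$. Then $D_h$ acts on
$\Psi$ as
\begin{equation}\label{Dbulk}
 \tilde h(u)\big(\ii\omega+N^{-1}\pa_u\big)
 +\sum_l\big(\tilde h(u+y_l/N)-\tilde h(u)\big)\pa_{y_l}.
\end{equation}
This is a series in $1/N$ whose leading term is a multiplication operator. Its
coefficients lie in the algebra $\cU'$ generated by $\pa_u$, by smooth
functions of $u$, and by the $\ell_n$ in the variables $y$. All bulk
estimates below are locally uniform in $\omega$.

In both cases $\Phi$ is localized, and $\|\Phi\|_r$ is bounded by a seminorm of
the test function, uniformly in $N$. Note that
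$\sum x_{l_1}^{n_1}\cdots x_{l_r}^{n_r}\pa_{l_1}\cdots\pa_{l_r}$ equals
$\ell_{n_1}\cdots\ell_{n_r}$ minus sums of the same kind and of lower order.
So, on expanding the kernels, we see that every element of $\cD$ acts as a
series with coefficients in $\cU$ or $\cU'$. The leading term is zero at
the edge and a multiplication operator in the bulk. The same reasoning applies
to a substitution $\lambda_i\mapsto\lambda_i+O(1/N)$ which is smooth in
$(\lambda_i,1/N)$, except that at the edge its leading term is $1$. We write
$\Lambda_N^V$ for the functional $\E\Phi$, and $\Lambda_N$ when $V=x^2/2$. At the
edge, all the series below are $1$ plus terms of positive degree in the
$\ell_n$, and they do not depend on $k$ or on $i_1,\dots,i_k$.

\medskip
First we change the potential. Form the observable $\Phi_t$ using $u_t$ and
$\zeta_t$. By \eqref{transport}, $\pa_t\Phi_t+ND_{h_t}\Phi_t=0$. So Lemma
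\ref{lem5} and Lemma \ref{lem3}(i) give
\begin{equation}\label{TV}
 \Lambda_N^V\simeq\Lambda_NT^V.
\end{equation}
In the bulk, the leading term of $T^V$ is multiplication by a nonvanishing
function, which equals $1$ when $\omega=0$. At the edge, write
$h_t(2+y)=c_1y+c_2y^2+\cdots$. The equation $\pa_t\zeta_t+h_t\zeta_t'=0$ gives
$\dot\gamma_t=-c_1\gamma_t$ and $\dot\alpha_t=-c_2-c_1\alpha_t$. As
$h_t(-2)=0$, we have $h_t[2,2,2,-2]=c_2/4-c_1/16$. Since $S_t(2)^2=\gamma_t^3$,
$$
 \frac{\gamma_t^2}\kappa K_t(2,2)
 =\frac1{\kappa\gamma_t}\Big(\frac{c_2}4-\frac{c_1}{16}\Big)
 =-\frac d{dt}\,\frac{1+4\alpha_t}{8\beta\gamma_t}.
$$
Put $\tau=\frac12-\frac1\beta$, so that $\frac1\kappa-1=-2\tau$. With
$\gamma_0=1$ and $\alpha_0=1/20$, \eqref{Dedge} yields
\begin{equation}\label{TVedge}
 T^V=\exp\Big(-2\tau\eps\int_0^1\gamma_tm_t(2)\,dt\;\ell_0
 -\eps^2\Big(\frac{1+4\alpha}{8\beta\gamma}-\frac3{20\beta}\Big)\ell_0^2\Big)
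 +O(\eps^3).
\end{equation}

\medskip
Next we change $N$ in the Gaussian ensemble. Put $a_0=-\infty$ and
$a_1=+\infty$, and let $\iota\in\{0,1\}$. At the edge we use only $\iota=0$.
As $a\to a_\iota$, one eigenvalue of $J+ae_1e_1^T$ escapes to $a_\iota$. The
others converge to the eigenvalues of $J$ with its first row and column
removed. Multiplied by $(N/(N-1))^{1/2}$, these form the Gaussian ensemble of
size $N-1$. The escaping eigenvalue drops out of our observables. Thus
$\Lambda_{N-1}$ is $\E_{a_\iota}$ applied to the observable of size $N-1$,
evaluated at the points $(N/(N-1))^{1/2}\lambda_i$. Expanding this
substitution, and applying \eqref{aflow} and Lemma \ref{lem3}(i), we obtain
\begin{equation}\label{rec}
 \Lambda_{N-1}\simeq\Lambda_NT^\iota.
\end{equation}

We compute $T^\iota$ up to $O(N^{-2})$, so the $A_j$ with $j\geq2$ can be
dropped. Put $\Delta=4-x^2=4\pi^2\rho^2$ and $Y=(\iota-u)/\rho$. Then
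$Y'=1+xY/\Delta$, and elementary integration gives
\begin{equation}\label{ints}
\begin{gathered}
 G:=\int_0^{a_\iota}\frac{da}q=Y-\frac x2,\qquad
 \int_0^{a_\iota}\frac{a\,\pa_aq}{q^3}\,da=\frac Y\Delta,\\
 \int_0^{a_\iota}\frac{a\,da}{q^3}=\frac1\Delta+\frac{3xY}{\Delta^2}.
\end{gathered}
\end{equation}
For $\iota=0$ these formulae continue analytically to $x=2$, where the last two
integrals equal $-1/6$ and $1/20$.

The part of $A_0+A_1/N$ other than $-aD_{1/q}D_{1/q^2}/M$ is a vector field. It
moves each eigenvalue according to
$$
 \frac{dx}{da}=\frac1{Nq}+\frac{a\,\pa_aq}{\kappa N^2q^3}.
$$
The substitution $a\mapsto1/a$ reverses the path of integration and changes the
sign of $da/q$. Hence
$\int_0^{a_\iota}\pa_x(1/q)\big(\int_0^ada'/q\big)da=\frac12GG'$, and the flow
from $0$ to $a_\iota$ is
$$
 x\mapsto x+\frac GN+\frac1{N^2}\Big(\frac{GG'}2+\frac Y{\kappa\Delta}\Big)
 +O(N^{-3}).
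$$
After multiplication by $(N/(N-1))^{1/2}=1+\frac1{2N}+\frac3{8N^2}+\cdots$,
this becomes
\begin{equation}\label{map}
 x\mapsto x+\frac YN+\frac{YY'+Y}{2N^2}-\frac{2\tau Y}{N^2\Delta}+O(N^{-3}).
\end{equation}
Up to $O(N^{-3})$, the first three terms are the flow $\varphi$ of the vector field $Y$ for
time $\log\frac N{N-1}$. Since $Yu'=u-\iota$, we have
$(N-1)u(\varphi(x))=Nu(x)-\iota$. So $\varphi$ leaves each $\eta_i$
unchanged at the edge, and replaces each $X_i$ by $X_i-\iota$ in the bulk.

By \eqref{Dedge} and \eqref{Dbulk}, the remaining operator
$-aD_{1/q}D_{1/q^2}/M$ acts to leading order as
$-\eps^5a\kappa^{-1}q(a,2)^{-3}\ell_0^2$ at the edge, and as multiplication by
$a\omega^2\rho^2/(\kappa Nq^3)$ in the bulk. These commute with the leading
term of the flow, so they contribute their integrals over $a$. Using
\eqref{ints} and \eqref{map}, we find at the edge
\begin{equation}\label{Tedge}
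 T^0=1+\frac\tau3\eps^4\ell_0-\frac{\eps^5}{10\beta}\ell_0^2+O(\eps^6).
\end{equation}
In the bulk, including the factor $N/(N-1)$ from the normalization of $\Phi$,
we find
\begin{equation}\label{Tbulk}
 T^\iota=e^{-\ii\omega\iota}\Big[1+\frac1N\Big(1+\frac{\omega^2}{2\pi^2\beta}
 +(u-\iota)(\pa_u+r)\Big)+O(N^{-2})\Big].
\end{equation}
Here $r=-2\ii\omega\tau/\Delta-3x\rho\,\omega^2/(\kappa\Delta^2)$, regarded as
a function of $u$, is the same for both values of $\iota$.

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) By \eqref{Tedge}, Lemma \ref{lem3}(ii) applies with $p=0$, and gives
$$
 L(N)=\exp\Big(\tau\eps\ell_0-\frac{3\eps^2}{20\beta}\ell_0^2\Big)+O(\eps^3).
$$
By \cite[Theorem 1.1]{RRV}, the vector
$(N^{2/3}(\lambda_{i_l}-2))_{l\leq k}$ converges in law to
$(\fa_{i_l})_{l\leq k}$ in the Gaussian case. This identifies $\Lambda_\infty$.
Together with \eqref{TV}, we obtain $\Lambda_N^V\simeq\Lambda_\infty LT^V$.
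Define $b$ by
$$
 \gamma b=\tau\Big(1-2\int_0^1\gamma_tm_t(2)\,dt\Big).
$$
Then $\xi_i=\eta_i-\gamma b\eps-(\alpha/\gamma)\eps^2\eta_i^2+\cdots$.
Expanding this last substitution and using \eqref{TVedge}, we get
\eqref{edge}. The term of order $\eps$ cancels, and
\begin{equation}\label{L2}
 L_2=-\frac\alpha\gamma\ell_2-\frac{1+4\alpha}{8\beta\gamma}\ell_0^2.
\end{equation}

(ii) Lemma \ref{lem6} holds for $\xi_k$ as well. Let
$\chi_1\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, with $0\leq\chi_1\leq1$.
Apply \eqref{edge} with $m=2$ and the single index $k$ to
$e^{\ii sx}\chi_1(x/N^\delta)$, first for $s=0$ and then for
$N^\delta\leq|s|\leq2N^\delta$. The seminorm is $O(N^{C\delta})$ with $C$
independent of $\delta$. For small $\delta$, Lemma \ref{lem6} then shows that
$\PP(|\fa_k|>2N^\delta)$ and $|\E e^{\ii s\fa_k}|$ are $O(N^{-1/2})$. As
$\delta$ is arbitrary, $\fa_k$ has all moments, and its characteristic function
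decays faster than any power. The derivatives of the characteristic function
are bounded, so by interpolation they also decay rapidly. Hence $F_k'$ is a
Schwartz function.

Let $\phi$ be a real Schwartz function whose characteristic function
$\int e^{\ii sx}\phi(x)\,dx$ equals $1$ on $[-1,1]$. Put
$\Theta(x)=\int_{-\infty}^x\phi$ and
$\tilde F(s)=\E\,\Theta(N^\delta(s-\xi_k))$. The Fourier--Stieltjes transforms
of $\tilde F$ and of the law of $\xi_k$ agree on $[-N^\delta,N^\delta]$. By Lemma
\ref{lem6}, both are $O(N^{-\infty})$ elsewhere. Also
$|\tilde F'|\leq CN^\delta$. Esseen's smoothing inequality, with a cutoff at an
arbitrarily large power of $N$, gives
$\sup_s|\PP(\xi_k\leq s)-\tilde F(s)|=O(N^{-\infty})$.

Now apply \eqref{edge}, with $m+1$ in place of $m$, to
$\psi(x)=\Theta(N^\delta(s-x))\chi_1(x/N^\delta)$. Choose $\delta$ so small
that the seminorm is $O(N^{1/3})$, uniformly in $s$. The formal adjoint $L_j^*$
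maps $F_k'$ to a Schwartz function, and all moments of $\phi$ of positive order
vanish. Therefore
$$
 \E(L_j\psi)(\fa_k)=\int_{-\infty}^sL_j^*F_k'+O(N^{-\infty}),
$$
and likewise $\E\psi(\fa_k)=F_k(s)+O(N^{-\infty})$. Since $L_j$ has no constant
term and $\ell_n^*=-\pa\circ x^n$, the integral has the form
$\sum_{l\geq1}p_{jl}F_k^{(l)}$. This proves \eqref{cdf}, and \eqref{L2} gives
\eqref{first}.

(iii) It remains to find a symmetry of the formal series. The operator
$U\mapsto\int_0^\infty g(a,v,x)U(ae^{-v})\,dv$ inverts $q+\theta/M$. So by
\eqref{exact}, the formal series $U(a)$ with $\E_a\simeq\E_0U(a)$, $a\leq0$,
is the solution of
$$
 \theta U=\frac\kappa M\big(a+(1+\theta/M)a^{-1}-x\big)^{-1}\star U,
 \qquad U(0)=1.
$$
Here the inverse is expanded in $1/M$, and $R(x)\star U$ means that $R(x)$ is
applied to $U$ in the variable $a$, after which each resulting function $h(x)$ is
replaced by a factor $\sum_ih(\lambda_i)\pa_i$ on the right. Put
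$n=N-1/\beta$, so that $\kappa n=M-\frac12$, and multiply $a$, $x$ and the
$\lambda_i$ by $(N/n)^{1/2}$. The equation becomes
\begin{equation}\label{sym}
 \theta U=\frac1n\big(a+c(\theta)a^{-1}-x\big)^{-1}\star U,\qquad
 c(\theta)=1+\frac{\theta+1/2}{\kappa n}.
\end{equation}
Its solution is found by quadratures, order by order in $1/n$. Each coefficient
has limits at $a=0$ and $a=-\infty$, where its $\theta$-derivatives tend to
zero. Put $W(n)=U(-\infty)$.

Let $\Gamma(\theta)$ be the series in $1/n$, with polynomial coefficients, for
which $\Gamma(0)=1$ and $\Gamma(\theta+1)=c(\theta)\Gamma(\theta)$. Conjugation
by $\Gamma(\theta)$ turns $a+c(\theta)a^{-1}$ into $c(\theta-1)a+a^{-1}$. The
substitution $a\mapsto1/a$ changes $\theta$ into $-\theta$, and turns this
operator into $a+c(-\theta-1)a^{-1}$. Hence $(\Gamma(\theta)U)(1/a)$ solves
\eqref{sym} with $-n$ in place of $n$. Its values at $0$ and $-\infty$ are
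$W(n)$ and $1$. Thus $W(n)W(-n)=1$.

In the rescaled coordinate $x$, the variables in (iii) for the sizes $N$ and
$N-1$ are
$$
 (n\pm\tfrac12)^{2/3}\Big(x\big(1\pm\tfrac1{2n}\big)^{-1/2}-2\Big).
$$
Let $C_\pm(n)$ be the corresponding substitutions, expanded in $n^{-1/3}$ in
terms of $n^{2/3}(x-2)$. In these variables the recurrence \eqref{rec} has
$T(n)=C_+^{-1}WC_-$. It is still $1+O(\eps^4)$, because the change of variables
from $\eta$ is a series $1+O(\eps)$, which changes by $O(\eps^4)$ from $N$ to
$N-1$. Replacing $n^{1/3}$ by $-n^{1/3}$ interchanges $C_+$ and $C_-$, so
$T(-n)=T(n)^{-1}$. The series $L(N')$ of Lemma \ref{lem3}(ii) is the unique
solution of $L(n-\frac12)=L(n+\frac12)T(n)$ with leading term $1$. By the
symmetry just proved, $L(-N')$ is another solution. Hence $L$ is even in
$N'^{-1/3}$. The passage to distribution functions is as in (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
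We now display the dependence on $\omega$. By \eqref{rec},
$\Lambda_N^\omega(T^0-T^1)\simeq0$, that is,
$$
 (1-e^{-\ii\omega})\Lambda_N^\omega\simeq\sum_{j\geq1}N^{-j}\Lambda_N^\omega R_j,
 \qquad R_j\in\cU'.
$$
If $\operatorname{dist}(\omega,2\pi\Z)\geq N^{-1+\delta}$, each use of this
relation gains a factor $N^{-\delta}$. With \eqref{TV}, it follows that
\begin{equation}\label{nonres}
 \Lambda_N^{V,\omega}(\Psi)=O(N^{-\infty})\qquad\text{if }
 \operatorname{dist}(\omega,2\pi\Z)\geq N^{-1+\delta}.
\end{equation}

Let $\omega=2\pi n$. Write $\Psi=(1-u)\Psi+u\Psi$, and apply \eqref{rec} with
$\iota=0$ to the first term and with $\iota=1$ to the second. Since
$$
 u(\pa_u+r)\big((1-u)\Psi\big)+(u-1)(\pa_u+r)(u\Psi)=-\Psi,
$$
equation \eqref{Tbulk} gives
$$
 \Lambda_{N-1}^\omega\simeq\Lambda_N^\omega
 \Big(1+\frac{2n^2}{\beta N}+O(N^{-2})\Big).
$$
Lemma \ref{lem3}(ii) applies with $p=2n^2/\beta$. The limit $\Lambda_\infty$ is
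a distribution on $(0,1)\times\R^k$. Multiplying
$\Lambda_N^\omega(T^0-T^1)\simeq0$ by $N^{p+1}$ and letting $N\to\infty$, we get
$\Lambda_\infty(\pa_u+r)=0$. Hence
$\Lambda_\infty=\exp(\int_{1/2}^ur)\,du\otimes\cP_n$ for a distribution $\cP_n$
on $\R^k$. It is defined by the Gaussian ensemble alone. Now use \eqref{TV},
and remove the $u$-derivatives from $\Psi$ by integration by parts. The result is
\begin{equation}\label{res}
 \Lambda_N^{V,2\pi n}(\Psi)\simeq N^{-2n^2/\beta}\sum_{j\geq0}N^{-j}
 \int_0^1\cP_n\big(L_{n,j}(u)\Psi(u,\cdot)\big)\,du,
\end{equation}
where $L_{n,0}$ is a nonzero scalar and $L_{0,0}=1$.

Write $f(x)=\int\hat f(\omega)e^{\ii\omega x}d\omega$. The left side of
\eqref{bulk} equals
$$
 N\int\hat f(\omega)e^{-\ii\omega X}\Lambda_N^{V,\omega}(\chi\otimes\psi)\,d\omega.
$$
By \eqref{nonres}, only $\omega=2\pi n+s/N$ with $|s|\leq N^\delta$ contribute,
for finitely many $n$. For such $\omega$,
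$\Lambda_N^{V,\omega}(\chi\otimes\psi)
=\Lambda_N^{V,2\pi n}(e^{\ii su}\chi\otimes\psi)$. Apply \eqref{res} with error
$N^{-m-1}$ times a seminorm, and choose $\delta$ so small that the integrated
error is $O(N^{-m})$. Each main term is the Fourier transform in $s$ of a
function in $C_c^\infty(0,1)$. So the restriction $|s|\leq N^\delta$ can be
removed, and integration in $\omega$ gives \eqref{bulk}. Terms in
\eqref{bulk} with $2\pi n$ outside the support of $\hat f$ are $O(N^{-\infty})$.

Finally we identify $\cP_0$. For $k=0$, the semicircle law gives $\cP_0=1$. For
$k\geq1$, take $V=x^2/2$, $X=N/2$, $f\geq0$ with $\int f=1$, and
$0\leq\chi,\psi\leq1$ with $\chi(1/2)=1$. By \cite{VV} the points $X_i-X$
converge in law to Sine$_\beta$. Let $\cP$ be the Palm law in the statement.
Fatou's lemma, applied to $\psi$ and to $1-\psi$, gives
$\cP_0(\psi)\geq\cP(\psi)$ and $1-\cP_0(\psi)\geq1-\cP(\psi)$. So $\cP_0=\cP$.
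\end{proof}

\begin{remark}
For the largest eigenvalue, no other affine normalization gives an error
$o(N^{-2/3})$, whatever $V$ and $\beta$ may be. Otherwise the correction in
\eqref{first} would be a linear combination of $F_1'$ and $sF_1'$. As $\alpha$
and $1+4\alpha$ do not both vanish, the density $F_1'$ would be the exponential
of a polynomial of degree at most three, and hence Gaussian. But
$\log(1-F_1(s))\sim-\frac23\beta s^{3/2}$ as $s\to\infty$ by \cite{RRV}.
\end{remark}

We now supply the two postponed proofs.

\begin{proof}[Proof of Lemma \ref{lem4}]
The entry $J_{11}=\sum_jw_j\lambda_j$ is centered normal with variance $1/M$,
and is independent of the other entries. So the law of $J+ae_1e_1^T$ has density
$\exp(Ma\sum_jw_j\lambda_j-Ma^2/2)$ with respect to that of $J$. First order
perturbation theory gives
$$
 \pa_a\E_a\Phi=\sum_i\E_a[w_i\,\pa_i\Phi].
$$
Weighting the Dirichlet law by $Nw_i$ raises its $i$th parameter by one. By the
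usual representation through gamma variables, the weighted law is that of
$e^{-v}w+(1-e^{-v})e_i$, where $v$ is exponential with rate $M$ and independent
of $w$. Hence, for a function $G$ of the eigenvalues,
$$
 \E_a[w_iG]=\frac MN\int_0^\infty e^{-Mv-\frac M2a^2(1-e^{-2v})}\,
 \E_{ae^{-v}}\big[e^{Ma(1-e^{-v})\lambda_i}G\big]\,dv.
$$
Taking $G=\pa_i\Phi$ and summing over $i$ gives \eqref{exact}.

Under the hypotheses of the second part, $q\geq c(1+a^2)$ for $x\in I$, and each
$\theta^l\pa_x^sq$ is $O(1+a^2)$. Therefore
$$
 |\theta^l\pa_x^sg|\leq CN\exp\Big(-c'N\int_0^v(1+a^2e^{-2v'})\,dv'\Big),
$$
and, treating $v\leq1$ and $v\geq1$ separately,
\begin{equation}\label{gbound}
 \int_0^\infty v^n\sup_{x\in I}|\theta^l\pa_x^sg|\,dv\leq\frac{CN^{-n}}{1+a^2}.
\end{equation}
The operator $\theta$ commutes with $a\mapsto ae^{-v}$. So \eqref{exact} and
\eqref{gbound} show, by induction on $l$, that
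$|\theta^l\pa_a\E_a\Phi|\leq C(1+a^2)^{-1}\|\Phi\|_{l+1}$. In particular
$|\theta^l\E_a\Phi|\leq C\|\Phi\|_l$. We may thus expand $\E_{ae^{-v}}$ in $v$
by Taylor's theorem, and obtain
\begin{equation}\label{taylor}
 \pa_a\E_a\Phi\simeq\sum_{n\geq0}\big((-\theta)^n\E_a\big)[D_{g_n}\Phi],
 \qquad g_n=\int_0^\infty\frac{v^n}{n!}\,g\,dv.
\end{equation}
Here $\theta$ acts on $\E_a$ only. Since $\pa_vg=-Mq(ae^{-v},x)g$, repeated
integration by parts expands $g_n$ in powers of $1/N$, starting with $N^{-n}$.
In particular,
$$
 g_0=\frac1q+\frac{\theta q}{Mq^3}+O(N^{-2}),\qquad
 g_1=\frac1{Mq^2}+O(N^{-2}).
$$
By \eqref{gbound}, the coefficients and remainders in all these expansions are
$O((1+a^2)^{-1})$, and they remain so under $\theta$ and $\pa_x$.

We can therefore use \eqref{taylor} to eliminate the derivatives on its own
right side. A term $N^{-j}\theta^n\E_a$ with $n\geq1$ is replaced by terms having
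either the same $j$ and a smaller $n$, or a larger $j$. Modulo $N^{-m}$ the
process stops after finitely many steps. Each step introduces a factor $a$
together with a new kernel of size $(1+a^2)^{-1}$, so the bounds are preserved.
This proves \eqref{aflow}. The terms of order $1/N$ are $D_{\theta q/q^3}/M$
and $-aD_{1/q}D_{1/q^2}/M$, as stated.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem5}]
We drop the index $t$ except on $h_t$. All constants are uniform in $t$. Put
$\nu=\sum_i\delta_{\lambda_i}-N\mu$, and let $\sigma$ be the arcsine law on
$[-2,2]$. Fix an interval $I_1$ in the interior of $I_0$, with $[-2,2]$ in the
interior of $I_1$. We need two standard a priori bounds, whose proofs we recall
for the sake of uniformity: with probability $1-O(N^{-\infty})$,
\begin{equation}\label{apriori}
 \|\nu\|_{H^{-1}(\R)}\leq CN^{2/3}\qquad\text{and}\qquad
 \lambda_1,\dots,\lambda_N\in I_1.
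\end{equation}

Write the density of the unordered points as $Z^{-1}e^{-\kappa\mathcal H}$, and
let $\mathcal E$ be the minimal energy. Jensen's inequality with respect to
$\mu^{\otimes N}$ gives $\log Z\geq-\kappa N^2\mathcal E-CN$. Now use
$-\log|x|\geq-\frac12\log(x^2+N^{-2})$, the boundedness of $\rho$, the inequality
$\nu(V_{\rm eff})\geq0$, and the Fourier representation of the regularized
logarithm. They give
$$
 \mathcal H\geq N^2\mathcal E+\int_0^\infty|\hat\nu(s)|^2e^{-s/N}\frac{ds}s
 -CN\log N.
$$
So the integral is at most $N^{4/3}$ with probability $1-O(N^{-\infty})$.
Together with $|\hat\nu|\leq2N$, this gives the first bound.

For the second bound, condition on all but one of the unordered points, and
suppose that they satisfy the first. The remaining point has density
proportional to $e^{-\kappa NU}$, where $U=V-\frac2N\sum_j\log|\cdot-\lambda_j|$.
Regularizing the logarithm shows that $U\geq V_{\rm eff}-o(1)$ uniformly on
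$I_0$. The potential $\int\log|x-y|\,d\sigma(x)$ is nonnegative and vanishes on
$[-2,2]$, so $\sigma(U)\leq\sigma(V)=\min V_{\rm eff}$. By Jensen's inequality
the normalizing constant is at least $c\exp(-\kappa N\min V_{\rm eff})$. Hence
the point lies outside $I_1$ with probability $O(e^{-cN})$. This proves
\eqref{apriori}.

For $h$ and $f$ analytic on $I_0$, put
$$
 \Xi h(x)=V'(x)h(x)-2\int h[x,y]\,d\mu(y),\qquad
 Hf(x)=\frac1{S(x)}\int f[x,y]\,d\sigma(y).
$$
On $(-2,2)$ we have $\Xi h=2\,\mathrm{p.v.}\!\int h(y)(x-y)^{-1}d\mu(y)$. By the
inversion formula for the finite Hilbert transform, $\Xi Hf=f-\sigma(f)$ there,
and hence on $I_0$ by analyticity. Integrate the vector field
$\sum_ih(\lambda_i)\pa_i$ by parts, after cutting $h$ off outside $I_1$. Using
\eqref{apriori}, we obtain the loop equation
\begin{equation}\label{loop}
\begin{gathered}
 \E[G\,\nu(\Xi h)]\simeq\frac1\kappa\E[D_hG]
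 +\Big(\frac1\kappa-1\Big)\mu(h')\,\E G+\frac1{\kappa N}\E[G\,Q_h],\\
 Q_h=\kappa\iint h[x,y]\,d\nu(x)\,d\nu(y)+(1-\kappa)\,\nu(h'),
\end{gathered}
\end{equation}
with error $O(N^{-\infty})\|G\|_1$.

Integration by parts in $y$ gives
$\Xi h_t=-2\int\log|x-y|\,d(\mu_1-\mu_0)(y)$ on $(-2,2)$. Thus
$\Xi h_t=-\pa_tV_t+\text{const}$ on $I_0$. Taking $G=\Phi-\E\Phi$ in
\eqref{loop}, we find
\begin{equation}\label{cov}
 \pa_t\E^t\Phi=\kappa N\Cov(\Phi,\nu(\Xi h_t))
 \simeq N\E[D_{h_t}\Phi]+\Cov(\Phi,Q_{h_t}).
\end{equation}

To expand the last covariance, consider, for an analytic kernel $K$ on
$I_0^{p+r}$, the quantity
$$
 [K]_{p,r}=\E\Big[N^{-r}\sum_{i_1,\dots,i_r}
 \int K(x_1,\dots,x_p;\lambda_{i_1},\dots,\lambda_{i_r})\,d\nu^{\otimes p}(x)\;
 \pa_{i_1}\cdots\pa_{i_r}\Phi\Big].
$$
By \eqref{apriori}, $|[K]_{p,r}|\leq CN^{2p/3}\|\Phi\|_r$. If $p\geq1$, apply $H$
to $K$ in the variable $x_1$ and use \eqref{loop}. This is immediate for product
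kernels, and it extends to all kernels by linearity and continuity in a $C^s$
norm. Since $D_h\nu(f)=\mu(hf')+N^{-1}\nu(hf')$, we obtain terms of the types
\begin{gather*}
 [\,\cdot\,]_{p-1,r+1},\qquad[\,\cdot\,]_{p-1,r},\qquad[\,\cdot\,]_{p-2,r},\\
 N^{-1}[\,\cdot\,]_{p-1,r},\qquad N^{-1}[\,\cdot\,]_{p,r},\qquad
 N^{-1}[\,\cdot\,]_{p+1,r},
\end{gather*}
with analytic kernels independent of $N$. For each of them the a priori bound
has improved by a factor of at least $N^{1/3}$. After finitely many steps, every
term either has $p=0$ or is $O(N^{-m})$. Thus
$$
 \E[\Phi\,Q_{h_t}]\simeq\sum_{j\geq0}N^{-j}\E[(b_j+B_j)\Phi]
$$
with constants $b_j$ and operators $B_j\in\cD$. Taking $\Phi=1$ shows that
$\E Q_{h_t}\simeq\sum N^{-j}b_j$. So the constants cancel in the covariance, and
\eqref{cov} gives \eqref{tflow}.

Finally, at order $N^0$ each factor $\nu(f)$ is replaced by $\kappa^{-1}D_{Hf}$,
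or by the constant $(\kappa^{-1}-1)\mu((Hf)')$, or else is paired with the other
factor to give a constant. Hence the first order part of $B_0$ is
$(\kappa^{-1}-1)D_{m_t}$ with $m_t$ independent of $\beta$. The second order
part is $\kappa^{-1}D_{K_t}$, where
$$
 K_t(x,y)=\frac1{S(x)S(y)}\iint h_t[x,y,x',y']\,d\sigma(x')\,d\sigma(y').
$$
For $h(x)=(z-x)^{-1}$, the double integral is
$((z-x)(z-y)(z^2-4))^{-1}=h[x,y,2,-2]$. By Cauchy's formula the same identity
holds for $h_t$. Lemma \ref{lem5} follows, and with it Theorems \ref{thm1}
and \ref{thm2}.
\end{proof}

\begin{thebibliography}{BEY2}

\bibitem[A]{A} T. Assiotis, \emph{BKT transition for Sine$_\beta$},
arXiv:2610.13484.

\bibitem[BFG]{BFG} F. Bekerman, A. Figalli and A. Guionnet, \emph{Transport maps
for $\beta$-matrix models and universality}, Comm. Math. Phys. 338 (2015),
589--619.

\bibitem[BV]{BV} A. Bloemendal and B. Vir\'ag, \emph{Limits of spiked random
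matrices I}, Probab. Theory Related Fields 156 (2013), 795--825.

\bibitem[Bo]{Bo} F. Bornemann, \emph{Asymptotic expansions of the limit laws of
Gaussian and Laguerre (Wishart) ensembles at the soft edge}, arXiv:2403.07628.

\bibitem[BG]{BG} G. Borot and A. Guionnet, \emph{Asymptotic expansion of $\beta$
matrix models in the one-cut regime}, Comm. Math. Phys. 317 (2013), 447--483.

\bibitem[BEY1]{BEY1} P. Bourgade, L. Erd\H os and H.-T. Yau, \emph{Universality
of general $\beta$-ensembles}, Duke Math. J. 163 (2014), 1127--1190.

\bibitem[BEY2]{BEY2} P. Bourgade, L. Erd\H os and H.-T. Yau, \emph{Edge
universality of beta ensembles}, Comm. Math. Phys. 332 (2014), 261--353.

\bibitem[BH]{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize
random matrix statistics}, arXiv:2607.07617.

\bibitem[C]{C} L. N. Choup, \emph{Edgeworth expansion of the largest eigenvalue
distribution function of GUE and LUE}, Int. Math. Res. Not. (2006), 61049.

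\bibitem[CDG]{CDG} O. Costin, P. Deift and D. Gioev, \emph{On the proof of
universality for orthogonal and symplectic ensembles in random matrix theory},
J. Stat. Phys. 129 (2007), 937--948.

\bibitem[DG]{DG} P. Deift and D. Gioev, \emph{Universality in random matrix
theory for orthogonal and symplectic ensembles}, Int. Math. Res. Pap. (2007),
rpm004.

\bibitem[DG2]{DG2} P. Deift and D. Gioev, \emph{Universality at the edge of the
spectrum for unitary, orthogonal and symplectic ensembles of random matrices},
Comm. Pure Appl. Math. 60 (2007), 867--910.

\bibitem[DF]{DF} P. Desrosiers and P. J. Forrester, \emph{Hermite and Laguerre
$\beta$-ensembles: asymptotic corrections to the eigenvalue density}, Nuclear
Phys. B 743 (2006), 307--332.

\bibitem[DM]{DM} L. Dumaz and M. Malvy, \emph{Long-range correlation of the
Sine$_\beta$ point process}, arXiv:2603.15289.

\bibitem[DE]{DE} I. Dumitriu and A. Edelman, \emph{Matrix models for beta
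ensembles}, J. Math. Phys. 43 (2002), 5830--5847.

\bibitem[FT]{FT} P. J. Forrester and A. K. Trinh, \emph{Optimal soft edge scaling
variables for the Gaussian and Laguerre even $\beta$ ensembles}, Nuclear Phys. B
938 (2019), 621--639.

\bibitem[H]{H} F. D. M. Haldane, \emph{Effective harmonic-fluid approach to
low-energy properties of one-dimensional quantum fluids}, Phys. Rev. Lett. 47
(1981), 1840--1843.

\bibitem[J]{J} K. Johansson, \emph{On fluctuations of eigenvalues of random
Hermitian matrices}, Duke Math. J. 91 (1998), 151--204.

\bibitem[JM]{JM} I. M. Johnstone and Z. Ma, \emph{Fast approach to the
Tracy--Widom law at the edge of GOE and GUE}, Ann. Appl. Probab. 22 (2012),
1962--1988.

\bibitem[KRV]{KRV} M. Krishnapur, B. Rider and B. Vir\'ag, \emph{Universality of
the stochastic Airy operator}, Comm. Pure Appl. Math. 69 (2016), 145--199.

\bibitem[RRV]{RRV} J. A. Ram\'irez, B. Rider and B. Vir\'ag, \emph{Beta
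ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. 24
(2011), 919--944.

\bibitem[Sh]{Sh} M. Shcherbina, \emph{Change of variables as a method to study
general $\beta$-models: bulk universality}, J. Math. Phys. 55 (2014), 043504.

\bibitem[VV]{VV} B. Valk\'o and B. Vir\'ag, \emph{Continuum limits of random
matrices and the Brownian carousel}, Invent. Math. 177 (2009), 463--508.

\end{thebibliography}
\end{document}
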